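\documentclass{amsart}
\usepackage{amssymb,latexsym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Products and the duality of entropy]{Products of Banach function spaces and the duality of entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the entropy numbers of a multiplication operator between Banach sequence spaces $E$ and $F$ change at most by an absolute factor when $E$ and $F$ are replaced by the pointwise products $E\cdot G$ and $F\cdot G$. We deduce that Pietsch's duality conjecture holds for all such operators, with no change of index. In particular $N(T^{\circ},CK^{\circ})\le N(K,T)$ for any two unconditional convex bodies in $\mathbb R^{n}$, where $C$ is an absolute constant.
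\end{abstract}
\maketitle

\section*{Introduction.}
By a {\it Banach sequence space} we mean a real Banach function space over $\mathbb N$ which contains the unit vectors and has the Fatou property. The unit ball $B_{E}$ of such a space is convex, solid, and compact for coordinatewise convergence. We write $E'$ for the associate space of $E$, and $E\cdot F$ for the space of pointwise products, with the quasi-norm whose unit ball is $B_{E}\cdot B_{F}$. The space of multipliers from $E$ into $F$ is denoted by $M(E,F)$. Lozanovskii's factorization theorem \cite{Loz} states that
\[B_{E}\cdot B_{E'}=B_{\ell_{1}}.\]
Starting from this theorem, Schep \cite{Schep} showed that a common factor can be cancelled from an inclusion between product spaces, that $M(E,F)$ is the associate space of $E\cdot F'$, and that $F=E\cdot M(E,F)$ for many pairs of spaces. Kolwicz, Le\'snik and Maligranda \cite{KLM} gave the cancellation law the form $M(E\cdot G,F\cdot G)=M(E,F)$. Thus the norm of a multiplier depends only on the formal quotient $E/F$. We will prove that the same is true of its degree of compactness. Over a non-atomic measure no non-zero multiplier is compact, which is why we work with sequence spaces.

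Let $N(K,T)$ be the least number of translates of $T$ which cover $K$. The {\it entropy numbers} of a multiplier $m$ are
\[e_{k}(m:E\to F)=\inf\{\epsilon>0: N(mB_{E},\epsilon B_{F})\le 2^{k}\},\qquad k=0,1,2,\dots\]
(the usual index is $k+1$). Our main result says that if $B_{E_{2}}\cdot B_{F_{1}}\subset B_{E_{1}}\cdot B_{F_{2}}$, then
\[e_{k}(m:E_{2}\to F_{2})\le C\,e_{k}(m:E_{1}\to F_{1})\]
for all $m$ and $k$, with an absolute constant $C$. In particular, for arbitrary Banach sequence spaces $E$, $F$ and $G$,
\begin{align*}
e_{k}(m:E\to F)&\approx e_{k}(m:E\cdot G\to F\cdot G)\\
&\approx e_{k}(m:E\cdot F'\to \ell_{1})\approx e_{k}(m:F'\to E'),
\end{align*}
where $\approx$ means equality up to absolute constant factors.

The last equivalence is our principal motivation. Pietsch \cite{Pietsch} asked in 1972 whether an operator and its adjoint have comparable entropy numbers. The question is usually stated as the {\it duality conjecture}: there are absolute constants $a$ and $b$ such that
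\[N(T^{\circ},aK^{\circ})\le N(K,T)^{b}\]
for all symmetric convex bodies $K,T\subset\mathbb R^{n}$. K\"onig and Milman \cite{KM} treated the range in which $\log N(K,T)$ is at least proportional to $n$. Artstein, Milman and Szarek \cite{AMS} proved the conjecture when one of the bodies is an ellipsoid. With Tomczak-Jaegermann \cite{AMST} they extended this to bodies with bounded $K$-convexity constant, and E.~Milman \cite{EM} proved the inequality for all bodies up to factors logarithmic in $n$. For multipliers, the closest results known to us are the formula of Gordon, K\"onig and Sch\"utt \cite{GKS} for the case $E=F$, and the estimates of Sch\"utt \cite{Schutt} and of Edmunds and Netrusov \cite{EN1} for the identity map between symmetric spaces. Our theorem proves the conjecture, with $b=1$, for every pair of bodies which are unconditional with respect to the same basis. It needs neither permutation invariance nor $K$-convexity. We make no claim about operators which are not multipliers.

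The paper has four sections. In section 1 we replace translates of $T$ by images of $T$ under diagonal maps of small determinant. The resulting quantity is comparable with $\log N(K,T)$, and it does not increase when both sets are multiplied by a third. In section 2 we show that the third set can also be cancelled. This rests on Lozanovskii's theorem and on a counting lemma, and it already gives the duality conjecture for unconditional bodies with some constant $b$. In section 3 we reduce $b$ to $1$ and prove the main theorem. Section 4 contains the duality theorem, an interpolation inequality for Calder\'on spaces, and formulas for all entropy numbers of a multiplier whenever one of the two spaces is a factor of the other.

\section{Covering by dilates}
We work in $\mathbb R^{n}$ until the end of the proof of Theorem \ref{finite}. Products, powers and inequalities of vectors are taken coordinatewise. The letters $K$, $T$ and $G$ denote non-empty compact sets which are {\it solid}, i.e., which contain with $x$ every $y$ with $|y|\le|x|$. Such a set is a {\it body} if $0$ is an interior point of it. For $\theta>0$ put $K^{\theta}=\{x:|x|^{1/\theta}\in K\}$.

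Fix $0<p\le 1$ and let $\kappa=2^{1/p}$. We call $K$ {\it $p$-convex} if $K^{p}$ is convex. In that case $K+K\subset\kappa K$, because $|x+y|^{p}\le|x|^{p}+|y|^{p}$. Convex sets are $p$-convex, and by the Cauchy--Schwarz inequality a product of two convex sets is $\frac12$-convex. The constants $C,C_{1},C_{2},\dots$ depend only on $p$. We write $\log$ for the logarithm to base $2$, and $P_{A}$ for the projection onto the coordinates in $A$.

A set is {\it $T$-separated} if the difference of any two distinct points of it lies outside $T$. A maximal $T$-separated subset of $K$ has at least $N(K,T)$ elements. If $T$ is $p$-convex, then a $\kappa T$-separated subset of $K$ has at most $N(K,T)$ elements. For $0<\theta\le1$ the function $s(t)=\operatorname{sgn}(t)|t|^{\theta}$ satisfies $|s(t)-s(t')|\le 2|t-t'|^{\theta}$, so that
\begin{equation}\label{power}
N(K^{\theta},2T^{\theta})\le N(K,T)\qquad(0<\theta\le1).
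\end{equation}

For a real number $k\ge0$, a {\it $k$-family} is a non-empty set $\mathcal V$ of at most $2^{k}$ vectors $v\in\{0,1,2,\dots\}^{n}$, each satisfying $\sum_{i}v_{i}\le k$. For a body $T$ let $L(K,T)$ be the least $k$ for which there is a $k$-family $\mathcal V$ with
\[K\subset\bigcup_{v\in\mathcal V}2^{v}T.\]
It is immediate from the definition that for every body $G$ and every $\theta>0$
\begin{equation}\label{rules}
L(K\cdot G,T\cdot G)\le L(K,T),\qquad L(K^{\theta},T^{\theta})\le\lceil\theta\rceil L(K,T).
\end{equation}
We will also use the quantities
\[\pi_{A}(K)=\max_{x\in K}\prod_{i\in A}|x_{i}|,\qquad D(K,T)=\max_{A}\log\frac{\pi_{A}(K)}{\pi_{A}(T)}.\]
Here $\pi_{\emptyset}=1$, so that $D(K,T)\ge0$. Note that $\pi_{A}(K\cdot T)=\pi_{A}(K)\pi_{A}(T)$.

Our first lemma is the volume argument of \cite{GKS}.

\begin{lemma}\label{dilate}
Let $T$ be a $p$-convex body and let $w\ge1$ be a vector. Then $N(wT,\kappa^{3}T)\le\prod_{i}w_{i}$. Consequently $\log N(K,\kappa^{3}T)\le 2L(K,T)$ for every $K$.
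\end{lemma}
\begin{proof}
Let $A=\{i:w_{i}>\kappa\}$ and let $Y$ be a maximal $\kappa^{2}T$-separated subset of $wP_{A}T$. The sets $y+\kappa P_{A}T$ with $y\in Y$ are disjoint, and they lie in $wP_{A}T+wP_{A}T\subset\kappa wP_{A}T$. Comparing volumes in $\mathbb R^{A}$ we get $|Y|\le\prod_{i\in A}w_{i}$. If $x\in wT$, then $P_{A}x\in y+\kappa^{2}T$ for some $y\in Y$ and $x-P_{A}x\in\kappa T$. Hence $x\in y+\kappa^{3}T$. For the last statement, apply this to each vector $w=2^{v}$ of a covering family.
\end{proof}

For the converse we have to shrink each point of $K$ into a multiple of $T$ by a diagonal map of controlled determinant. For symmetric spaces a related truncation of coordinates is used in \cite{EN1}. Here and below, the minimax theorem is the one for a continuous convex-concave function on a product of two compact convex sets \cite{Sion}.

\begin{lemma}\label{shrink}
Let $T$ be a convex body, let $k=\log N(K,T)$ and let $R\ge5$. Then for every $x\in K$ there is a vector $w\ge1$ such that $x\in RwT$ and
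\[\log\prod_{i}w_{i}\le\min\Big\{k,\ D(K,T)+\frac kR\Big\}.\]
\end{lemma}
\begin{proof}
Let $d$ be the minimum on the right and put $N=N(K,T)$. The set
\[\Gamma=\Big\{\phi\in[0,1]^{n}:\prod_{i}\phi_{i}\ge2^{-d}\Big\}\]
is compact and convex. We need $\phi\in\Gamma$ with $\sum_{i}\phi_{i}|x_{i}|y_{i}\le R$ for all $0\le y\in T^{\circ}$, for then we can take $w=1/\phi$. By the minimax theorem we may let $\phi$ depend on $y$. So fix $y$ and put $u=|x|y$. If $\sum_{i}u_{i}\le R$, take $\phi=1$. Otherwise choose $\lambda>0$ with $\sum_{i}\min(u_{i},\lambda)=R$, and put
\[\phi_{i}=\min(1,\lambda/u_{i}),\qquad\Delta=\sum_{i}\ln(1/\phi_{i}).\]
Then $\sum_{i}\phi_{i}u_{i}=R$, and it remains to show that $\Delta\le d\ln2$.

Let $\xi_{1},\dots,\xi_{n}$ be independent and uniformly distributed on $[-1,1]$. As $K$ is solid, we have $\xi x\in K$. Hence there is a $z$ such that $\xi x\in z+T$ with probability at least $1/N$. On this event $\sum_{i}y_{i}|\xi_{i}x_{i}-z_{i}|\le1$. With $t=e/\lambda$, Markov's inequality gives
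\[\frac1N\le e^{t}\prod_{i}\mathbb E\,e^{-ty_{i}|\xi_{i}x_{i}-z_{i}|}\le e^{t}\prod_{i}\int_{0}^{1}e^{-tu_{i}s}\,ds,\]
since each expectation is largest when $z_{i}=0$. If $u_{i}\ge\lambda$, the $i$-th integral is at most $1/(tu_{i})=e^{-1}\phi_{i}$. If $u_{i}<\lambda$, then by Jensen's inequality it is at most $(\int_{0}^{1}e^{-es}\,ds)^{u_{i}/\lambda}\le e^{-u_{i}/\lambda}$. In both cases it is at most $\phi_{i}\exp(-\min(u_{i},\lambda)/\lambda)$. Therefore
\begin{equation}\label{laplace}
\Delta+\frac{R-e}{\lambda}\le\ln N,
\end{equation}
and in particular $\Delta\le k\ln2$.

Now let $A=\{i:u_{i}>\lambda\}$ and $a=|A|$. We may assume $a\ge1$, since otherwise $\Delta=0$. As $y\in T^{\circ}$, the arithmetic-geometric mean inequality gives $\pi_{A}(T)\prod_{i\in A}y_{i}\le a^{-a}$. Thus $\prod_{i\in A}u_{i}\le a^{-a}2^{D(K,T)}$, and
\[\Delta\le D(K,T)\ln2+a\ln\frac1{a\lambda}\le D(K,T)\ln2+\frac1{e\lambda}.\]
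By \eqref{laplace} and the inequality $e(R-e)\ge R$, the last term is at most $(\ln N)/R$. This completes the proof.
\end{proof}

\begin{proposition}\label{compare}
If $T$ is a $p$-convex body, then $L(K,24^{1/p}T)\le\lceil1/p\rceil\log N(K,T)$.
\end{proposition}
\begin{proof}
Assume first that $T$ is convex and let $N=N(K,T)$. There are points $x_{1},\dots,x_{N}\in K$ with $K\subset\bigcup_{j}(x_{j}+2T)$. Let $w^{(j)}$ be the vector which Lemma \ref{shrink} gives for $x_{j}$ and $R=5$, and put $v^{(j)}=\lfloor\log w^{(j)}\rfloor$. These vectors form a $(\log N)$-family, and $x_{j}+2T\subset12\cdot2^{v^{(j)}}T$. Hence $L(K,12T)\le\log N$.

In the general case this estimate and \eqref{power} give $L(K^{p},24T^{p})\le\log N(K,T)$. Now apply \eqref{rules} with $\theta=1/p$.
\end{proof}

\section{Cancellation of a common factor}
To cancel a factor we will use the minimax theorem again. It produces convex combinations of the vectors $2^{-v}$, and we have to show that these are not much more numerous than the vectors $v$ themselves. The next lemma is the essential step. Its proof uses the chain rule for Shannon entropy, as does the proof of Shearer's lemma \cite{CGFS}.

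\begin{lemma}\label{count}
Let $\mathcal A$ and $\mathcal S$ be non-empty families of subsets of $\{1,\dots,n\}$, where every $A\in\mathcal A$ has at most $k$ elements. Assume that for every $A\in\mathcal A$ and all numbers $c_{i}\ge0$ $(i\in A)$ there is an $S\in\mathcal S$ with
\[S\subset A\quad\text{and}\quad\sum_{i\in S}c_{i}\ge\frac12\sum_{i\in A}c_{i}.\]
Then $|\mathcal A|\le e^{k}|\mathcal S|^{2}$.
\end{lemma}
\begin{proof}
Choose $A\in\mathcal A$ uniformly at random. Let $\delta_{i}$ be the indicator of the event $i\in A$, and let $q_{i}=\mathbb E(\delta_{i}\,|\,\delta_{1},\dots,\delta_{i-1})$. By the chain rule
\[\ln|\mathcal A|=\mathbb E\sum_{i\in A}\ln\frac1{q_{i}}+\mathbb E\sum_{i\notin A}\ln\frac1{1-q_{i}}.\]
The second term equals $\mathbb E\sum_{i}(1-q_{i})\ln\frac1{1-q_{i}}$, which is at most $\mathbb E\sum_{i}q_{i}=\mathbb E|A|\le k$.

To estimate the first term, put $Z_{S}=\prod_{i\in S}\delta_{i}/q_{i}$ for each $S\in\mathcal S$, where $0/0=0$. Conditioning successively, starting with the largest index in $S$, we find that $\mathbb EZ_{S}\le1$. For each outcome $A$, the hypothesis with $c_{i}=\ln(1/q_{i})$ gives
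\[\frac12\sum_{i\in A}\ln\frac1{q_{i}}\le\ln\max_{S\in\mathcal S}Z_{S}\le\ln\sum_{S\in\mathcal S}Z_{S}.\]
By Jensen's inequality the first term is therefore at most $2\ln|\mathcal S|$.
\end{proof}

\begin{remark}
Halving $A$ repeatedly writes it as a union of about $\log k$ members of $\mathcal S$. That argument would put an extra factor $\log k$ in the exponent, and the purpose of the lemma is to avoid it.
\end{remark}

\begin{proposition}\label{hull}
Let $\mathcal V$ be a $k$-family and let $\Phi$ be the convex hull of $\{2^{-v}:v\in\mathcal V\}$. Then the set $\mathcal U=\{\lfloor\log(1/\phi)\rfloor:\phi\in\Phi\}$ has at most $2^{7k}$ elements, and $\sum_{i}u_{i}\le k$ for all $u\in\mathcal U$.
\end{proposition}
\begin{proof}
Let $\phi=\sum_{v}\alpha_{v}2^{-v}$ be a convex combination and let $u=\lfloor\log(1/\phi)\rfloor$. By the concavity of the logarithm $u\le\sum_{v}\alpha_{v}v$. Hence $\sum_{i}u_{i}\le k$, and $A=\supp u$ has at most $k$ elements.

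If $i\in A$, then $\phi_{i}\le\frac12$, so the vectors $v$ with $v_{i}=0$ have total weight at most $\frac12$. For all $c_{i}\ge0$ we thus have
\[\sum_{v}\alpha_{v}\sum_{i\in A\cap\supp v}c_{i}\ge\frac12\sum_{i\in A}c_{i}.\]
So Lemma \ref{count} applies to the family $\mathcal A$ of supports of vectors in $\mathcal U$ and the family $\mathcal S$ of all subsets of supports of vectors in $\mathcal V$. Since $|\mathcal S|\le4^{k}$, we get $|\mathcal A|\le e^{k}2^{4k}$. At most $\binom{\lfloor k\rfloor}{|A|}\le2^{k}$ vectors of $\mathcal U$ have a given support $A$. Hence $|\mathcal U|\le e^{k}2^{5k}\le2^{7k}$.
\end{proof}

We can now reverse the first inequality of \eqref{rules}.

\begin{theorem}\label{cancel}
Let $T$ and $G$ be convex bodies. Then $L(K,4T)\le7L(K\cdot G,T\cdot G)$ for every $K$.
\end{theorem}
\begin{proof}
Let $k=L(K\cdot G,T\cdot G)$, let $\mathcal V$ be a corresponding $k$-family, and let $\Phi$ and $\mathcal U$ be as in Proposition \ref{hull}. Fix $0\le x\in K$. For $\phi\in\Phi$, $0\le y\in T^{\circ}$ and $z\ge0$ with $\sum_{i}z_{i}\le1$ put
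\[f(\phi;y,z)=\sum_{i}\phi_{i}\sqrt{x_{i}y_{i}z_{i}}.\]
This function is linear in $\phi$ and concave in the pair $(y,z)$.

Let $y$ and $z$ be given. By Lozanovskii's theorem $z=gg'$ with $0\le g\in G$ and $0\le g'\in G^{\circ}$. As $xg\in K\cdot G$, there are $v\in\mathcal V$, $0\le t\in T$ and $0\le h\in G$ with $xg=2^{v}th$. Then
\[f(2^{-v};y,z)\le\sum_{i}\sqrt{2^{-v_{i}}x_{i}g_{i}\,y_{i}g_{i}'}=\sum_{i}\sqrt{t_{i}y_{i}}\sqrt{h_{i}g_{i}'}\le1.\]
By the minimax theorem there is a single $\phi\in\Phi$ with $f(\phi;y,z)\le1$ for all $y$ and $z$. Taking the supremum over $z$ we get $\sum_{i}\phi_{i}^{2}x_{i}y_{i}\le1$ for all $y$, i.e., $\phi^{2}x\in T$. For $u=\lfloor\log(1/\phi)\rfloor\in\mathcal U$ it follows that $x\in4\cdot2^{2u}T$. By Proposition \ref{hull} the set $\{2u:u\in\mathcal U\}$ is a $7k$-family.
\end{proof}

\begin{corollary}\label{coarse}
Let $T_{1}$ and $T_{2}$ be $p$-convex bodies and assume that $K_{2}\cdot T_{1}\subset K_{1}\cdot T_{2}$. Then
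\[\log N(K_{2},C_{1}T_{2})\le C_{1}\log N(K_{1},T_{1}).\]
\end{corollary}
\begin{proof}
Let $k=\log N(K_{1},T_{1})$ and $\lambda=24^{1/p}$. By the hypothesis, \eqref{rules} and Proposition \ref{compare},
\[L(K_{2}\cdot T_{1},\lambda T_{2}\cdot T_{1})\le L(K_{1}\cdot T_{2},\lambda T_{1}\cdot T_{2})\le L(K_{1},\lambda T_{1})\le\lceil1/p\rceil k.\]
Take $p$-th powers, cancel the convex body $T_{1}^{p}$ by Theorem \ref{cancel}, and take $(1/p)$-th powers. This gives $L(K_{2},4^{1/p}\lambda T_{2})\le7\lceil1/p\rceil^{2}k$, and Lemma \ref{dilate} finishes the proof.
\end{proof}

\section{The main theorem}
In this section we remove the factor in front of the logarithm in Corollary \ref{coarse}. The idea is to split the entropy into two parts. One part comes from the volume of a single coordinate section, and it can be compared directly, as in \cite{KM}. The other part can be divided by any constant if we enlarge $T$. We begin with the second fact.

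\begin{lemma}\label{drop}
For every $\epsilon>0$ there is an $R_{0}\ge1$, depending only on $p$ and $\epsilon$, such that for every $p$-convex set $K$ and every $p$-convex body $T$
\[\log N(K,R_{0}T)\le4D(K,T)+\epsilon\log N(K,T).\]
\end{lemma}
\begin{proof}
Assume first that $K$ and $T$ are convex, and put $N=N(K,T)$ and $D=D(K,T)$. We claim that for some $R$ depending only on $\epsilon$
\begin{equation}\label{dropL}
L(K,RT)\le D+\epsilon\log N.
\end{equation}
Fix an integer $t\ge\max(5,2/\epsilon)$, and fix $N_{0}$ such that $1+M^{1/t}\ln M\le M^{2/t}$ for all $M\ge N_{0}$. For $x\in K$ the segment from $0$ to $x$ is covered by $N$ translates of $T$, so that $K\subset2NT$. If $N<N_{0}$, then \eqref{dropL} holds with $R=2N_{0}$.

Let $N\ge N_{0}$ and choose $x_{1},\dots,x_{N}\in K$ with $K\subset\bigcup_{j}(x_{j}+2T)$. Applying Lemma \ref{shrink} with $t$ in place of $R$ and rounding as before, we find integer vectors $v^{(j)}\ge0$ with
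\[\sum_{i}v_{i}^{(j)}\le D+\frac{\log N}{t},\qquad K\subset\bigcup_{j=1}^{N}3t\,2^{v^{(j)}}T.\]
Put $Q_{j}=3t^{2}2^{v^{(j)}}T$. The average of any $t$ of the vectors $|x_{l}|$, with repetitions allowed, belongs to $K$. Hence any $t$ of the points $x_{l}$ lie in a common $Q_{j}$. For every $Y\subset\{1,\dots,N\}$ we therefore have
\[|Y|^{t}\le\sum_{j=1}^{N}|\{l\in Y:x_{l}\in Q_{j}\}|^{t},\]
so some $Q_{j}$ contains $x_{l}$ for at least $N^{-1/t}|Y|$ indices $l\in Y$. Choosing such sets greedily, we cover all the points $x_{l}$ by at most $1+N^{1/t}\ln N\le N^{\epsilon}$ of the $Q_{j}$. The corresponding vectors $v^{(j)}$ show that \eqref{dropL} holds with $R=3t^{2}+2$. This proves the claim.

In the general case apply \eqref{dropL} to $K^{p}$ and $2T^{p}$, with $\epsilon/(2\lceil1/p\rceil)$ in place of $\epsilon$. We have $D(K^{p},2T^{p})\le pD(K,T)$ and $p\lceil1/p\rceil\le2$. Thus \eqref{power} and \eqref{rules} give
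\[L(K,(2R)^{1/p}T)\le2D(K,T)+\frac\epsilon2\log N(K,T),\]
and the result follows from Lemma \ref{dilate}.
\end{proof}

In the next lemma the volume of $P_{A}K$ is taken in $\mathbb R^{A}$, and it equals $1$ if $A$ is empty.

\begin{lemma}\label{volume}
Let $K$ be $p$-convex and let $A$ and $B$ be disjoint. Then
\begin{gather*}
\pi_{A}(K)\le\vol(P_{A}K)\le C^{|A|}\pi_{A}(K),\\
\pi_{A\cup B}(K)\le\pi_{A}(K)\pi_{B}(K)\le\kappa^{|A|+|B|}\pi_{A\cup B}(K).
\end{gather*}
\end{lemma}
\begin{proof}
The second line follows from $P_{A}K+P_{B}K\subset\kappa K$. If $\pi_{A}(K)=0$, then $P_{A}K$ has volume zero. Otherwise let $0\le z\in P_{A}K$ attain $\pi_{A}(K)$. Then $P_{A}K$ contains the box with corner $z$, which gives the lower estimate. The vector $z^{p}$ maximizes the product of the coordinates in $A$ over the convex set $(P_{A}K)^{p}$. Differentiating along the segment from $z^{p}$ to $|x|^{p}$ we get $\sum_{i\in A}(|x_{i}|/z_{i})^{p}\le|A|$ for all $x\in P_{A}K$. Hence
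\[\vol(P_{A}K)\le\int_{\mathbb R^{A}}\exp\Big(|A|-\sum_{i\in A}\frac{|x_{i}|^{p}}{z_{i}^{p}}\Big)dx=\Big(e\int_{\mathbb R}e^{-|s|^{p}}ds\Big)^{|A|}\pi_{A}(K).\qedhere\]
\end{proof}

\begin{theorem}\label{finite}
Let $K_{1},K_{2}$ be $p$-convex sets and let $T_{1},T_{2}$ be $p$-convex bodies in $\mathbb R^{n}$ such that $K_{2}\cdot T_{1}\subset K_{1}\cdot T_{2}$. Then
\[N(K_{2},CT_{2})\le N(K_{1},T_{1}),\]
where $C$ depends only on $p$.
\end{theorem}
\begin{proof}
Let $C_{1}$ be the constant of Corollary \ref{coarse}, and let $R_{0}$ be the number which Lemma \ref{drop} gives for $\epsilon=1/C_{1}$. We will choose $R\ge\kappa C_{1}$ at the end. The constants below do not depend on $R$.

For $S\subset\{1,\dots,n\}$ put $\rho(S)=\pi_{S}(K_{1})/\pi_{S}(T_{1})$. The hypothesis implies that
\begin{equation}\label{ratio}
\pi_{S}(K_{2})\le\rho(S)\,\pi_{S}(T_{2}).
\end{equation}
Choose a set $A$ for which $R^{-|A|}\rho(A)$ is maximal, and call the maximum $2^{\Delta}$. Comparison with the empty set shows that $\rho(A)>0$. Let $B$ be the complement of $A$, and put
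\[a=|A|,\qquad h=\log N(P_{B}K_{1},\kappa^{2}P_{B}T_{1}).\]

We first estimate $N(K_{1},T_{1})$ from below. Let $Y_{A}$ and $Y_{B}$ be maximal $\kappa^{2}T_{1}$-separated subsets of $P_{A}K_{1}$ and $P_{B}K_{1}$. Then $|Y_{B}|\ge2^{h}$, and by Lemma \ref{volume}
\[|Y_{A}|\ge\frac{\vol(P_{A}K_{1})}{\vol(\kappa^{2}P_{A}T_{1})}\ge2^{-C_{2}a}\rho(A).\]
The set $\kappa^{-1}(Y_{A}+Y_{B})$ lies in $K_{1}$, and it is $\kappa T_{1}$-separated because $T_{1}$ is solid. Hence
\begin{equation}\label{lower}
\log N(K_{1},T_{1})\ge\Delta+a\log R-C_{2}a+h.
\end{equation}

Next we cover $P_{A}K_{2}$. Let $Y$ be a maximal $\kappa RT_{2}$-separated subset of it. The sets $y+RP_{A}T_{2}$ with $y\in Y$ are disjoint and lie in $P_{A}K_{2}+RP_{A}T_{2}$. By recording in which coordinates the first summand is the larger one in modulus, we see that this sum is contained in the union of the $2^{a}$ sets
\[2P_{S}K_{2}+2RP_{A\setminus S}T_{2},\qquad S\subset A.\]
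By \eqref{ratio} and the choice of $A$ we have $\pi_{S}(K_{2})\le R^{|S|}2^{\Delta}\pi_{S}(T_{2})$. So by Lemma \ref{volume} each of these sets has volume at most
\[C^{a}R^{a}2^{\Delta}\pi_{S}(T_{2})\pi_{A\setminus S}(T_{2})\le(\kappa C)^{a}2^{\Delta}\vol(RP_{A}T_{2}).\]
This bounds $|Y|$, and we obtain
\begin{equation}\label{upperA}
\log N(P_{A}K_{2},\kappa RP_{A}T_{2})\le\Delta+C_{3}a.
\end{equation}

Finally we cover $P_{B}K_{2}$. For $S\subset B$, Lemma \ref{volume} gives $\rho(A\cup S)\ge\kappa^{-a-|S|}\rho(A)\rho(S)$. The maximality of $A$ then implies $(\kappa R)^{-|S|}\rho(S)\le\kappa^{a}$. Together with \eqref{ratio} this shows that
\[D(P_{B}K_{2},\kappa RP_{B}T_{2})\le a\log\kappa=a/p.\]
The hypothesis of the theorem is preserved by $P_{B}$. Since $\kappa R\ge C_{1}\kappa^{2}$, Corollary \ref{coarse} gives $\log N(P_{B}K_{2},\kappa RP_{B}T_{2})\le C_{1}h$. By Lemma \ref{drop} it follows that
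\begin{equation}\label{upperB}
\log N(P_{B}K_{2},R_{0}\kappa RP_{B}T_{2})\le4a/p+h.
\end{equation}

As $K_{2}\subset P_{A}K_{2}+P_{B}K_{2}$, the estimates \eqref{upperA} and \eqref{upperB} yield
\[\log N(K_{2},R_{0}\kappa^{2}RT_{2})\le\Delta+(C_{3}+4/p)a+h.\]
If we choose $R$ with $\log R\ge C_{2}+C_{3}+4/p$, then by \eqref{lower} the right hand side is at most $\log N(K_{1},T_{1})$.
\end{proof}

We now pass to infinite dimensions. We call a quasi-normed sequence space {\it $p$-convex} if its unit ball is solid, $p$-convex, compact for coordinatewise convergence, and contains a positive multiple of each unit vector. Banach sequence spaces, and products of two of them, are $\frac12$-convex. Let $P_{n}$ be the projection onto the first $n$ coordinates.

\begin{lemma}\label{limit}
Let $F$ be a $p$-convex sequence space and let $K$ be a set of sequences with $N(P_{n}K,P_{n}B_{F})\le N$ for all $n$. Then $N(K,\kappa B_{F})\le N$.
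\end{lemma}
\begin{proof}
If $z\notin\kappa B_{F}$, then $P_{n}z\notin\kappa B_{F}$ for all large $n$, since $B_{F}$ is closed. So a finite $\kappa B_{F}$-separated subset of $K$ remains separated under $P_{n}$ for large $n$, and it has at most $N$ elements. A maximal such subset gives the covering.
\end{proof}

\begin{theorem}\label{main}
Let $E_{1},F_{1},E_{2},F_{2}$ be $p$-convex sequence spaces such that
\[B_{E_{2}}\cdot B_{F_{1}}\subset B_{E_{1}}\cdot B_{F_{2}}.\]
Then for every sequence $m$ and every $k\ge0$
\[e_{k}(m:E_{2}\to F_{2})\le C\,e_{k}(m:E_{1}\to F_{1}),\]
where $C$ depends only on $p$.
\end{theorem}
\begin{proof}
Let $\epsilon>e_{k}(m:E_{1}\to F_{1})$. The sets $K_{j}=P_{n}(mB_{E_{j}})$ and $T_{j}=\epsilon P_{n}B_{F_{j}}$ satisfy the hypotheses of Theorem \ref{finite}, and $N(K_{1},T_{1})\le2^{k}$. Hence $N(K_{2},CT_{2})\le2^{k}$ for all $n$. By Lemma \ref{limit} we get $e_{k}(m:E_{2}\to F_{2})\le\kappa C\epsilon$.
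\end{proof}

\section{Applications}
In this section all spaces are products of at most two Banach sequence spaces. We can therefore take $p=\frac12$, and all constants are absolute. We start with the equivalences stated in the introduction.

\begin{theorem}\label{equiv}
Let $E$, $F$ and $G$ be Banach sequence spaces and let $m\in M(E,F)$. Then for all $k\ge0$ the following hold.
\begin{itemize}
\item[(i)] $e_{k}(m:E\to F)\approx e_{k}(m:E\cdot G\to F\cdot G)$.
\item[(ii)] $e_{k}(m:E\to F)\approx e_{k}(m:E\cdot F'\to\ell_{1})$.
\item[(iii)] $e_{k}(m:E\to F)\approx e_{k}(m:F'\to E')$.
\end{itemize}
\end{theorem}
\begin{proof}
In each case the inclusion in Theorem \ref{main} is an equality, so the theorem applies in both directions. For (i) this is trivial. For (ii) and (iii) it follows from Lozanovskii's theorem, which gives $B_{E}\cdot B_{F'}\cdot B_{F}=B_{E}\cdot B_{\ell_{1}}$ and $B_{F'}\cdot B_{F}=B_{E}\cdot B_{E'}$.
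\end{proof}

\begin{corollary}\label{bodies}
There is an absolute constant $C$ such that for every $n$ and all unconditional convex bodies $K,T\subset\mathbb R^{n}$
\[N(T^{\circ},CK^{\circ})\le N(K,T).\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{finite}, using $T^{\circ}\cdot T=K\cdot K^{\circ}$.
\end{proof}

\begin{remark}
Part (iii) also holds, for the Banach space adjoint, when $E$ and $F$ have $1$-unconditional bases but lack the Fatou property. In these spaces and in their duals we have $\|x\|=\sup_{n}\|P_{n}x\|$. The proof of Lemma \ref{limit} then shows that the entropy numbers of a diagonal operator, and those of its adjoint, agree within a factor $2$ with the suprema of those of their finite sections. To the sections we apply Theorem \ref{equiv}, whose proof works equally over a finite set.
\end{remark}

Edmunds and Netrusov \cite{EN2} showed that entropy numbers do not satisfy the expected inequality for the real interpolation method. For multipliers between Calder\'on spaces the inequality does hold. Here $E^{\theta}$, with $0<\theta<1$, is the Banach sequence space with unit ball $B_{E}^{\theta}$.

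\begin{theorem}
Let $E_{0},E_{1},F_{0},F_{1}$ be Banach sequence spaces, let $0<\theta<1$ and let $m\in M(E_{0},F_{0})\cap M(E_{1},F_{1})$. Then for all $k,l\ge0$
\[e_{k+l}(m:E_{0}^{1-\theta}\cdot E_{1}^{\theta}\to F_{0}^{1-\theta}\cdot F_{1}^{\theta})\le C\,e_{k}(m:E_{0}\to F_{0})^{1-\theta}\,e_{l}(m:E_{1}\to F_{1})^{\theta}.\]
\end{theorem}
\begin{proof}
We may assume $m\ge0$. The proof of \eqref{power} works for sequences as well. Combining it with Theorem \ref{equiv}(i) we get
\begin{align*}
e_{k}(m^{1-\theta}:E_{0}^{1-\theta}\cdot E_{1}^{\theta}\to F_{0}^{1-\theta}\cdot E_{1}^{\theta})&\le C\,e_{k}(m:E_{0}\to F_{0})^{1-\theta},\\
e_{l}(m^{\theta}:F_{0}^{1-\theta}\cdot E_{1}^{\theta}\to F_{0}^{1-\theta}\cdot F_{1}^{\theta})&\le C\,e_{l}(m:E_{1}\to F_{1})^{\theta}.
\end{align*}
The result follows by composing the two multipliers.
\end{proof}

We conclude by showing that every factorization theorem yields a formula for entropy numbers.

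\begin{theorem}\label{factor}
Let $E$, $F$ and $G$ be Banach sequence spaces and let $m\in M(E,F)$.
\begin{itemize}
\item[(i)] If $B_{F}=B_{E}\cdot B_{G}$, then
\[e_{k}(m:E\to F)\approx\inf\Big\{\|m/w\|_{G}:w\ge1,\ \prod_{i}w_{i}\le2^{k}\Big\}.\]
\item[(ii)] If $B_{E}=B_{F}\cdot B_{G}$, then
\[e_{k}(m:E\to F)\approx\inf\big\{\epsilon>0:|\epsilon^{-1}mB_{G}\cap\mathbb Z^{\mathbb N}|\le2^{k}\big\}.\]
\end{itemize}
\end{theorem}
\begin{proof}
In case (i), Theorem \ref{main} gives $e_{k}(m:E\to F)\approx e_{k}(m:\ell_{\infty}\to G)$. If $w$ is admissible and $\|m/w\|_{G}\le\epsilon$, then $mB_{\ell_{\infty}}\subset\epsilon wB_{G}$. By Lemmas \ref{dilate} and \ref{limit} this implies $e_{k}(m:\ell_{\infty}\to G)\le16\epsilon$. Conversely, let $\epsilon>e_{k}(m:\ell_{\infty}\to G)$. Lemma \ref{shrink}, applied to $x=P_{n}m$, gives admissible sequences $w^{(n)}$ with $\|P_{n}m/w^{(n)}\|_{G}\le5\epsilon$. A subsequence converges coordinatewise to an admissible $w$, and $\|m/w\|_{G}\le5\epsilon$ by the Fatou property.

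In case (ii), Theorem \ref{main} gives $e_{k}(m:E\to F)\approx e_{k}(m:G\to\ell_{\infty})$. For every solid set $K$ of sequences
\[N(K,B_{\ell_{\infty}})\le|K\cap\mathbb Z^{\mathbb N}|\le N(K,\tfrac13B_{\ell_{\infty}}).\]
The first inequality follows by rounding towards zero, and the second holds because a translate of $\frac13B_{\ell_{\infty}}$ contains at most one integer point. This proves (ii).
\end{proof}

Schep proved in \cite[Theorem 3.8]{Schep} that $F=E\cdot M(E,F)$ isometrically whenever $E$ is $q$-convex and $F$ is $q$-concave, with constants one, for some $1<q<\infty$. For all such pairs part (i) applies with $G=M(E,F)$. If the roles of $E$ and $F$ are exchanged, part (ii) applies with $G=M(F,E)$.

\begin{example}
Let $1\le q<s\le\infty$ and $\frac1r=\frac1q-\frac1s$, so that $B_{\ell_{q}}=B_{\ell_{s}}\cdot B_{\ell_{r}}$. Let $m\in\ell_{r}$ be positive and non-increasing, and put
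\[\lambda_{k}=\sup_{j\ge1}\,(2^{-k}m_{1}\cdots m_{j})^{1/j}.\]
Then the sequence $w^{*}=\max(1,m/\lambda_{k})$ has product $2^{k}$. It attains the infimum in Theorem \ref{factor}(i). Indeed, for every admissible $w$ the inequality $e^{t}\ge1+t$ gives
\[\Big(\frac{m_{i}}{w_{i}}\Big)^{r}\ge\Big(\frac{m_{i}}{w_{i}^{*}}\Big)^{r}\Big(1+r\ln\frac{w_{i}^{*}}{w_{i}}\Big)\ge\Big(\frac{m_{i}}{w_{i}^{*}}\Big)^{r}+r\lambda_{k}^{r}\ln\frac{w_{i}^{*}}{w_{i}},\]
and the sum of the last terms is non-negative. Hence for all $k$
\[e_{k}(m:\ell_{s}\to\ell_{q})\approx\Big(\sum_{i}\min(m_{i},\lambda_{k})^{r}\Big)^{1/r},\]
with absolute constants. The limiting case $s=q$ is the formula $e_{k}\approx\lambda_{k}$ of \cite{GKS}. For $s\ne q$, two-sided estimates under regularity assumptions on $m$ were obtained by K\"uhn \cite{Kuhn} and Fischer \cite{Fischer}. No such assumption is needed here.
\end{example}

\end{document}
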